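\documentclass[12pt]{report}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{teo}{Theorem}[chapter]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{defi}[teo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mh}{\mathbb{H}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Jj}{\mathcal{J}}
\newcommand{\gG}{\mathfrak{g}}
\newcommand{\hG}{\mathfrak{h}}
\newcommand{\zG}{\mathfrak{z}}
\newcommand{\mG}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\red}{\mathrm{red}}
\def\E#1#2{\left\langle #1,#2\right\rangle}
\def\Dim{\noindent\emph{Proof : }}
\def\cvd{\nopagebreak\par\rightline{$_\blacksquare$}}

\title{Universality for $(3+1)$-dimensional\\ spacetimes of constant curvature}
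\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a {\it universality theorem} for the moduli spaces of maximal globally hyperbolic $(3+1)$-spacetimes of constant curvature. It has two sides.
\smallskip

(a) {\it Prescribed topology}: every closed stably parallelizable manifold of even dimension is diffeomorphic to a union of connected components of the moduli space of anti de Sitter spacetimes over some closed hyperbolic $3$-manifold. Every finitely presented group is thus the fundamental group of a component, every finite complex is a retract of a union of components, and some components are exotic spheres.
\smallskip

(b) {\it Independence of the curvatures}: over the same $3$-manifold one can prescribe a second, unrelated manifold of the same dimension as a union of components of the de Sitter moduli space, while the flat spacetimes form a vector space of that dimension.
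\smallskip

The $3$-manifolds are long Dehn fillings of cusped manifolds whose {\it bending deformations} are related by an exact Wick rotation. We show that the deformations which survive the filling are governed by an explicit holomorphic {\it potential}, and that the combinatorics of the cusped manifold can be designed so as to prescribe this potential to any finite order.
\end{abstract}

\tableofcontents

\chapter{General view of the results}\label{INTRO}

In dimension $2+1$ the parameter space of spacetimes does not remember the curvature. By Mess \cite{M} and Scannell \cite{Sc1}, the maximal globally hyperbolic (MGH) spacetimes of constant curvature $\kappa=0,\pm1$ over a closed surface of genus $g\geq2$ form, up to time orientation, a cell of dimension $12g-12$. Benedetti and Bonsante \cite{BB} explained this by canonical Wick rotations and rescalings, and closed their work by asking for a similar theory in higher dimension. Behind that question lies a more basic one: {\it what do the parameter spaces look like in the physical dimension $3+1$, and how are they related?} We show that for $\kappa=\pm1$ their components can be as complicated as one wishes, and that components can be prescribed independently for the two signs.

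\section{Parameter spaces in dimension $3+1$}

Let $M$ be a closed oriented hyperbolic $3$-manifold. The future complete flat MGH spacetimes with Cauchy surface $M$ are parametrized by the vector space $H^1(\pi_1M,\R^{3,1})$, by Bonsante \cite{Bo} and Barbot \cite{Ba1}.

The holonomy of a de Sitter ($\kappa=1$) or anti de Sitter ($\kappa=-1$) spacetime takes values in
\[
G_1=SO_0(4,1)\qquad\text{or}\qquad G_{-1}=SO_0(3,2).
\]
Denote by $\Xx_\kappa(M)$ the (Hausdorff) space of conjugacy classes of reductive representations $\pi_1M\to G_\kappa$. A representation is {\it Fuchsian} if it is conjugate to a hyperbolic holonomy with values in $SO_0(3,1)\subset G_\kappa$.

An AdS spacetime is determined by its holonomy. By Barbot--M\'erigot \cite{BM} and Barbot \cite{Ba2}, these holonomies are Anosov and fill a union of connected components of $\Xx_{-1}(M)$. The AdS moduli space is thus a basic example of a higher dimensional Teichm\"uller space \cite{BK}. It was expected to consist of the deformations of the Fuchsian points only (see \cite[Question 5.2]{Q} and the introduction of \cite{Ba2}). Deformations of Fuchsian points are provided by bending \cite{JM} and by its branched versions \cite{MST}. The non-standard AdS spacetimes of Lee--Marquis \cite{LM} and Monclair--Schlenker--Tholozan \cite{MST} have dimension at least $4+1$.

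De Sitter spacetimes correspond to flat conformal structures on $M$ \cite{Sc1}, and their moduli space is locally homeomorphic to $\Xx_1(M)$. It contains the space of quasi-Fuchsian representations of $\pi_1M$ in ${\rm Isom}(\mh^4)$.

\section{Universality}

We say that $X\subset\Xx_\kappa(M)$ is a {\it smooth union of components} if it is compact and open, and is a smooth manifold whose tangent space at every point $[\rho]$ is the whole Zariski tangent space $H^1(\pi_1M,\Ad\,\rho)$. A representation is {\it $\eps$-almost Fuchsian} if it admits an equivariant spacelike immersion of $\tilde M$ in $\mh^4$ (for $\kappa=1$) or in $AdS^4$ (for $\kappa=-1$) with principal curvatures in $(-\eps,\eps)$.

\begin{teo}\label{MAIN}
Let $n\geq0$ be even, let $X_1$ and $X_{-1}$ be closed stably parallelizable smooth $n$-manifolds, not necessarily connected, and let $0<\eps<1$. There are infinitely many closed oriented hyperbolic $3$-manifolds $M$, of bounded volume, such that:
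\smallskip

(1) For $\kappa=1$ and $\kappa=-1$, the space $\Xx_\kappa(M)$ contains a smooth union of components diffeomorphic to $X_\kappa$.
\smallskip

(2) Each point of these components is $\eps$-almost Fuchsian, is not Fuchsian, and is the holonomy of an MGH spacetime of curvature $\kappa$ with Cauchy surface $M$.
\smallskip

(3) The space $H^1(\pi_1M,\R^{3,1})$ of flat spacetimes has dimension $n$.
\end{teo}

The proof is completed in Chapter \ref{DESIGN}. The following statement is deduced in Chapter \ref{COMP}.

\begin{cor}\label{COR}
Consider the connected components of the moduli spaces of MGH anti de Sitter spacetimes over closed hyperbolic $3$-manifolds.
\smallskip

(1) Every finitely presented group is the fundamental group of a compact component.
\smallskip

(2) Every finite connected simplicial complex is a retract of a compact component.
\smallskip

(3) Every closed connected orientable surface, and every homotopy sphere of positive even dimension, is diffeomorphic to a component.
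\smallskip

\noindent The same holds for the spaces of quasi-Fuchsian representations in $SO_0(4,1)$.
\end{cor}

In particular no Wick rotation--rescaling theory in dimension $3+1$ can identify the flat parameter space with the curved ones, whatever time function or rescaling functions it uses. For $n=0$, for instance, the static spacetime is the only future complete flat one, while there are as many isolated dS and AdS spacetimes as we like.

Universality for $3$-manifold groups was found by Kapovich and Millson \cite{KM}. Their theorem is about the singularities of character varieties, and does not produce holonomies of geometric structures. Theorem \ref{MAIN} is about entire components, made of discrete and faithful representations. Exotic conformal structures on closed hyperbolic $3$-manifolds go back to Apanasov \cite{Ap}.

\section{Wick rotation before and after Dehn filling}

In Chapter \ref{BEND} we glue cusped manifolds $N$ out of two kinds of blocks, along thrice-punctured spheres. The blocks of the first kind are those of Costantino--Thurston \cite{CT}; those of the second kind are flexible. The deformations of $N$ that preserve the cusps form a complex manifold $Z$. Its real points are representations in $G_1$ and its imaginary points are representations in $G_{-1}$. At this stage there is an exact Wick rotation, namely multiplication of the parameters by $i$.

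Each cusp $c$ has a shape $i\sqrt{W_c}$, which is a function on $Z$. In Chapter \ref{FILL} we prove that the representations of a long Dehn filling of $N$ are governed by the critical points of the {\it potential}
\begin{equation}\label{POT}
F=\sum_c k_c\,\frac{\xi_c}{\xi_c^2+W_c}\ ,
\end{equation}
where $\xi_c$ records the direction of the filling slope and $k_c$ its relative size. This is an analogue of the first order change of the Chern--Simons invariant in the theory of Neumann--Zagier \cite{NZ}. Dehn filling was used to prove rigidity in $SO(4,1)$ by Kapovich \cite{Ka1}, Scannell \cite{Sc2} and Francaviglia--Porti \cite{FP}; the relevant cuspidal cohomology is studied in \cite{BS, Mo}. Closest in spirit is the work announced by Ballas, Danciger, Lee and Marquis \cite{BDLM}, who use Dehn filling to find non-hyperbolic convex projective structures on closed hyperbolic $3$-manifolds; see also \cite{Wm}.

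Critical points are generically isolated. However, an orientation reversing symmetry of $N$ changes the sign of $F$, and the critical sets of such functions can be stable manifolds of positive dimension. In Chapter \ref{DESIGN} we build $N$ like a linear circuit, so that $F$ imitates a given polynomial. The real and the imaginary critical points of a polynomial can be chosen independently, and this gives Theorem \ref{MAIN}.

\chapter{Models and conventions}\label{MOD}

\section{The groups}\label{GROUPS}

Let $V=\R^{3,1}$, with orthonormal basis $e_0,\dots,e_3$ and $e_0$ timelike. Put $E_\kappa=V\oplus\R e$, where $e$ is orthogonal to $V$ and $\E ee=\kappa$. Then $G_\kappa=SO_0(E_\kappa)$ contains $H=SO_0(V)\cong PSL(2,\C)$. We write $Q_\kappa$ for the component through $e_0$ of $\{\E xx=-1\}\subset E_\kappa$, so that $Q_1=\mh^4$ and $Q_{-1}=AdS^4$.

The Lie algebra of $G=G_\kappa$ splits under $H$ as $\gG=\hG\oplus V$, where $v\in V$ acts by $x\mapsto\E xv e-\E xe v$. Let $R$ be the reflection which fixes $V$ and sends $e$ to $-e$. It acts on $\gG$ as $+1$ on $\hG$ and $-1$ on $V$.

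We identify $E_{-1}$ with $V\oplus\R\,ie\subset E_1\otimes\C$. Suppose that $x\mapsto g(x)\in G_1$ is an analytic germ at $0\in\R^k$ with $g(-x)=Rg(x)R$. Its holomorphic extension satisfies $\overline{g(x)}=Rg(x)R$ for imaginary $x$. Hence {\it it takes values in $G_{-1}$ on $i\R^k$}.

\section{Almost Fuchsian representations}

\begin{lem}\label{AF}
For $\eps<1$, an $\eps$-almost Fuchsian representation $\pi_1M\to G_\kappa$ is the holonomy of an MGH spacetime of curvature $\kappa$ with Cauchy surface $M$.
\end{lem}
\Dim Let $\phi:\tilde M\to Q_\kappa$ be the immersion and $\nu$ its unit normal. Consider the equivariant map
\[
\cos r\,\phi+\sin r\,\nu\quad(|r|<\pi/4,\ \kappa=-1),\qquad
\sinh r\,\phi+\cosh r\,\nu\quad(\tanh r>\eps,\ \kappa=1).
\]
By the bound on the principal curvatures it is a local diffeomorphism to anti de Sitter, respectively de Sitter, space. The induced metric has the form $-dr^2+g_r$. It is globally hyperbolic because $M$ is compact, and we take its maximal extension. \cvd

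For $\kappa=1$ such a representation is quasi-Fuchsian, by an argument of Epstein (see \cite{ES}).

\section{Odd $1$-forms}\label{ODDSEC}

Let $\iota(t,s)=(t,-s)$ be a linear involution of a real vector space $T^+\oplus T^-$, with trace $n\geq0$. A smooth $1$-form $\beta$ on an invariant open set is {\it $\iota$-odd} if $\iota^*\beta=-\beta$; the same term is used for functions.

\begin{defi}{\rm A zero of $\beta$ is {\it regular} if it lies in $T^+$ and $\dim\ker D\beta=n$ there. A {\it regular zero set} is a compact set of regular zeros which is open in $\beta^{-1}(0)$.}
\end{defi}

\begin{lem}\label{ODD}
Let $\beta_j\to\beta$ be a ${\rm C}^1$-convergent sequence of $\iota$-odd forms.
\smallskip

(1) A regular zero set $X$ of $\beta$ is a closed $n$-manifold with tangent bundle $\ker D\beta$. For large $j$, the form $\beta_j$ has a regular zero set diffeomorphic to $X$, and these sets converge to $X$.
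\smallskip

(2) A regular zero of $\beta$ at which all the $\beta_j$ vanish is a regular zero of $\beta_j$ for large $j$.
\end{lem}
\Dim Write $\beta=\beta^+dt+\beta^-ds$. Then $\beta^+$ is odd in $s$ and $\beta^-$ is even in $s$. Along $T^+$ the derivative $D\beta$ is therefore the direct sum of
\[
\partial_s\beta^+:T^-\to(T^+)^*\qquad\text{and}\qquad\partial_t\beta^-:T^+\to(T^-)^*.
\]
Its kernel has dimension $n$ exactly when the first map is injective and the second is onto. This is an open condition, whence (2).

As $\beta^+(t,0)=0$, injectivity of $\partial_s\beta^+$ gives a neighbourhood of $X$ in which all zeros of $\beta$, and of $\beta_j$ for large $j$, lie in $T^+$. There they are the zeros of the submersions $\beta^-(\cdot,0)$ and $\beta_j^-(\cdot,0)$. Compact transverse zero sets are stable, whence (1). \cvd

\chapter{Bending cusped manifolds}\label{BEND}

\section{Blocks and patterns}

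Let $\Delta$ be the boundary of a tetrahedron or of an octahedron. To its vertices $v$ we attach unit spacelike vectors $n_v$ spanning $V$, with $\E{n_u}{n_v}=-1$ for each edge $uv$. For the tetrahedron this determines them up to isometry. For the octahedron with vertices $\pm e_1,\pm e_2,\pm e_3$ we take $e_0\pm\sqrt2\,e_i$. For each triangle $a$ of $\Delta$ let $\nu_a\in V$ be a unit vector orthogonal to the three $n_v$, $v\in a$.

The planes $n_v^\perp$ and $\nu_a^\perp$ bound a right-angled ideal polyhedron $P\subset\mh^3$, which is the regular octahedron in the first case and the cuboctahedron in the second. We let $\nu_a$ point out of $P$. In the second case $\nu_a=\sqrt2\,e_0\pm e_1\pm e_2\pm e_3$.

The {\it block} $B$ of $\Delta$ is the double of $P$ along the faces $n_v^\perp$. The reflections $s_v$ in these faces generate a free product $\Lambda$ of groups of order two, and $\pi_1B$ is its even subgroup. The block has a totally geodesic thrice-punctured sphere in its boundary for each triangle of $\Delta$. It has an annular cusp, with group $\langle s_us_v\rangle$, for each edge $uv$.

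A {\it pattern} is a finite family of such $\Delta$, with a pairing of all their triangles by simplicial isomorphisms, whose result is connected. A pair of triangles is a {\it face} of the pattern. We orient the blocks. A bijection between the punctures of two oriented thrice-punctured spheres is induced by exactly one orientation reversing isometry, and we glue the blocks by these isometries. The horocycles of a given length match, so we obtain a complete oriented hyperbolic manifold $N$ of finite volume. Put $\Gamma=\pi_1N$, and let $\rho_0:\Gamma\to H$ be the holonomy.

The cusps $c$ of $N$ correspond to the classes of edges. The flat torus $T_c$ is a cyclic chain of annuli, whose core we call $\mu_c$. Let $\lambda_c\in H_1(T_c,\R)$ be orthogonal to $\mu_c$ and such that $(\mu_c,\lambda_c+a_c\mu_c)$ is a positive integral basis for some $a_c\in\R$.

A {\it mirror} is a simplicial involution $\iota$ of the pattern which acts antipodally on every octahedron and leaves no tetrahedron, face or cusp invariant. Each block has a reflection, exchanging the two copies of $P$, that acts trivially on $\Delta$. So a mirror is induced, block by block, by unique orientation reversing isometries. These fit together into an orientation reversing involution of $N$, again called $\iota$.

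\section{The bending family}

We first take $\kappa=1$. Tetrahedral blocks are not deformed. For an octahedron and a small $y\in\R^3$ with $y_1+y_2+y_3=0$, put
\[
n_{\pm e_i}(y)=h_ie_0\pm r_ie_i+y_ie,\qquad h_ih_j=1+y_iy_j\ \ (i\neq j),\qquad r_i^2=1+h_i^2-y_i^2 .
\]
Here $h_i$ and $r_i$ are the even analytic solutions with $h_i(0)=1$ and $r_i(0)=\sqrt2$. These are unit vectors, and adjacent ones still have product $-1$. The reflections in them define a representation of $\pi_1B$ in $G_1$.

Let $\Pi_a(y)$ be the plane orthogonal to the $n_v(y)$, $v\in a$. Let $g_a(y)\in G_1$ be the element close to $1$ which sends $n_v$ to $n_v(y)$ for $v\in a$, and $e$ to its normalized orthogonal projection on $\Pi_a(y)$. It conjugates the undeformed group of the boundary component $a$ to the deformed one. For tetrahedra put $g_a=1$.

Now assign a small angle $\theta_f$ to each face $f$. Suppose that $f$ pairs $a$ with $b$, and that in $\tilde N$ the second block is attached to the first one by the isometry $\varphi$ of $\mh^3$, so that $\varphi\nu_b=-\nu_a$. We replace $\varphi$ by
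\[
g_a\,\exp(\theta_f\nu_a)\,\varphi\,g_b^{-1}.
\]
This rule is symmetric in $a$ and $b$, and $\exp(\theta_f\nu_a)$ centralizes the undeformed group of the face. As in \cite{JM} we obtain an analytic family of representations
\[
\rho_x:\Gamma\to G_1,\qquad x=(y,\theta),
\]
where $y$ now collects the parameters of all octahedra. By construction $\rho_{-x}=R\rho_xR$. So for imaginary $x$ we get representations in $G_{-1}$, and for both signs the derivative at $0$ is the same linear map to $H^1(\Gamma,V)$.

A mirror acts on the parameters by fixing $y$ and permuting the $\theta_f$. It acts on conjugacy classes by $\rho\mapsto\hat\iota^{-1}(\rho\circ\iota_*)\hat\iota$, where $\hat\iota\in O(V)$ is a lift of $\iota$, extended by $\hat\iota e=e$. The map $e_i\mapsto-e_i$ ($i=1,2,3$) permutes the vectors $n_v(y)$, and the rest of the construction is natural. Hence $x\mapsto[\rho_x]$ is $\iota$-equivariant.

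\section{Cusp shapes}

\begin{prop}\label{CUSP}
For real $x$, after a conjugation analytic in $x$, the group $\rho_x(\pi_1T_c)$ acts by isometries on $\R^3=\partial\mh^4\setminus\{\infty\}$. The element $\mu_c$ acts by a fixed translation, and the linear part of $\lambda_c+a_c\mu_c$ is the rotation about that direction by the angle
\[
\Theta_c(x)=\sum_f\theta_f+\sum_\alpha\psi_\alpha(y).
\]
The sums run, with multiplicity, over the faces $f$ and the octahedral edges $\alpha$ met by $T_c$. The function $\psi_\alpha$ is odd, and $\psi_\alpha=\sqrt2\,y_i+O(|y|^3)$ if $\pm e_i$ are the vertices opposite to $\alpha$.

If $\Theta_c(x)=0$, then $\mu_c$ and $\lambda_c$ correspond to orthogonal translations. Put $W_c=|\lambda_c|^2/|\mu_c|^2$. If moreover $y=0$, or $T_c$ meets only tetrahedra, then
\begin{equation}\label{W}
W_c=\frac14\sum_{i,j}l_il_j\cos(\phi_i-\phi_j).
\end{equation}
Here $i,j$ run over the annuli of $T_c$; the length $l_i$ is $1$ for a tetrahedron and $\sqrt2$ for an octahedron; and $\phi_{i+1}-\phi_i$ is the angle $\theta_f$ of the face between two consecutive annuli.
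\end{prop}
\Dim Regard unit spacelike vectors as spheres in $\partial\mh^4$, and normalize $\rho_x(\mu_c)$ to be a translation of length $2$. Consider the chain of blocks around its fixed point $\infty$. In each of them the cusp corresponds to an edge $\alpha=uv$, lying in two triangles $a=uvw$ and $b=uvw'$.

The spheres $n_u(y)$ and $n_v(y)$ are planes orthogonal to $\mu_c$ at distance $1$. Between them lie $n_w(y)$ and $n_{w'}(y)$, two spheres of diameter $1$. If $l$ is the distance between their centres, then $\E{n_w(y)}{n_{w'}(y)}=1-2l^2$. So $l=1$ for a tetrahedron and $l=r_i$ for an octahedron. The centres project to the vertices of a polygonal line in the Euclidean plane $\R^3/\R\mu_c$.

The unit vectors of $\Pi_a(y)$ are the planes parallel to $\mu_c$ through the centre of $n_w(y)$. Thus $(g_a\nu_a,g_ae)$ defines an orthonormal frame of $\R^3/\R\mu_c$. Follow these frames along the chain, with first vector pointing forward. At a face they turn by $\theta_f$. Inside a block they turn by the angle $\psi_\alpha$ from $-g_a\nu_a$ to $g_b\nu_b$, which is given by
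\[
\sin\psi_\alpha=\E{g_ae}{g_b\nu_b}=\E{g_ae-g_be}{g_b\nu_b}.
\]
This proves the formula for $\Theta_c$. The angle $\psi_\alpha$ is zero for a tetrahedron, and is odd in $y$.

Take $a=(e_1,e_2,e_3)$ and $b=(e_1,e_2,-e_3)$. To first order,
\[
g_ae=e-\tfrac1{\sqrt2}(y_1e_1+y_2e_2+y_3e_3),\qquad g_be=e-\tfrac1{\sqrt2}(y_1e_1+y_2e_2-y_3e_3).
\]
Since $\nu_b=\sqrt2\,e_0+e_1+e_2-e_3$, we get $\psi_\alpha=\sqrt2\,y_3$ to first order.

The planes $n_u(y)$, $n_v(y)$ and their translates under $\mu_c$ are common to all blocks of the chain. Hence $\lambda_c+a_c\mu_c$ shifts the $\mu_c$-direction by an integer length, which by continuity does not depend on $x$. So if $\Theta_c=0$, then $\lambda_c$ is orthogonal to $\mu_c$ and is the period of the polygonal line. In an undeformed block the side of this line is parallel to $\nu_b$, and (\ref{W}) follows. \cvd

\begin{defi}{\rm A pattern is {\it non-degenerate} if the linear map $\theta\mapsto(\Theta_c(0,\theta))_c$ is onto.}
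\end{defi}

From now on patterns are non-degenerate. The equations $\Theta_c=0$ then define a germ of complex manifold $Z$ at $0$, invariant under $x\mapsto-x$ and under complex conjugation. Let $Z_1$ be its real locus and $Z_{-1}$ its imaginary locus. An equivariant linear projection to $T_0Z$ is a chart in which all these symmetries, and a mirror if present, are linear.

Each $W_c$ is even and analytic on $Z_1$. So it extends holomorphically to $Z$ and is real on $Z_{-1}$. For a mirror, $W_{\iota c}=W_c\circ\iota$.

For $x\in Z_1$, an element $g_c(x)$ close to $1$ conjugates $\rho_x|_{\pi_1T_c}$ to a parabolic representation in $H$ with $\lambda_c/\mu_c=i\sqrt{W_c(x)}$. Choosing $\log g_c(x)$ in an $R$-invariant complement of the centralizer, we get an analytic map with $g_c(-x)=Rg_c(x)R$. By Section \ref{GROUPS}, {\it the same description of the cusps holds on $Z_{-1}$}.

\section{Infinitesimal deformations}

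\begin{lem}\label{BLOCK}
A class in $H^1(\pi_1B,V)$ that vanishes on every annular cusp is zero if $\Delta$ is a tetrahedron. If $\Delta$ is an octahedron, it is the derivative of the above deformation in a unique direction $y$.
\end{lem}
\Dim We have $H^1(\pi_1B,V)=H^1(\Lambda,V)\oplus H^1(\Lambda,V\otimes{\rm sign})$. The vanishing condition is invariant under $\Lambda/\pi_1B$, so we may treat the summands separately.

A cocycle of the first summand is given by $z(s_v)=y_vn_v$, with $y_v\in\R$. Up to a constant factor it is the derivative of the motion $n_v+y_ve$. The coboundaries are the functions $y_v=\E{n_v}q$, $q\in V$. For the tetrahedron every function is of this kind. For the octahedron a complement is given by the antipodally invariant functions with zero sum.

A cocycle of the second summand is given by vectors $z_v=z(s_v)\in n_v^\perp$, and $z(s_us_v)=z_u-s_uz_v$. If it is trivial on $\langle s_us_v\rangle$, this vector lies in the image of $1-s_us_v$. So $z_u-z_v\in{\rm span}(n_u,n_v)$, which means that the affine lines $z_u+\R n_u$ and $z_v+\R n_v$ meet.

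The three lines of a triangle meet pairwise and have independent directions, so they are concurrent. Adjacent triangles share two lines, so all the lines pass through one point $q$. Then $z_v=(q+s_vq)/2$, and $z$ is a coboundary. \cvd

\begin{lem}\label{MV}
The derivative of $x\mapsto\rho_x$ at $0$ is an isomorphism onto the space of classes in $H^1(\Gamma,V)$ that vanish on all the $\mu_c$.
\end{lem}
\Dim By Proposition \ref{CUSP} it takes values in that space. The group of a block fixes no non-zero vector of $V$, and the group of a face fixes exactly its normal line. By the Mayer--Vietoris sequence, the classes that vanish on all blocks are parametrized bijectively by the $\theta_f$. Lemma \ref{BLOCK} accounts for the restrictions to the blocks. \cvd

A representation of $\pi_1T_c$ close to $\rho_0$ has a logarithm. This is a linear map $A:H_1(T_c,\R)\to\gG$ with commuting values, which we regard as a constant flat connection on $T_c$. The tangent class of a path of such representations is represented by the constant $1$-form $\dot A$. We write $A_0$ for the logarithm of $\rho_0$.

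\begin{prop}\label{CLEAN}
For each cusp let $m_c=\lambda_c+\xi_c\mu_c$, with $\xi_c\neq0$. Suppose that $z\in H^1(\Gamma,\gG)$ is represented on each $T_c$ by a constant form $\dot A$ with
\[
\dot A(m_c)=0,\qquad[A_0(m_c),\dot A(\mu_c)]=0 .
\]
Then $z$ is tangent to $Z_\kappa$.
\end{prop}
\Dim The $\hG$-component of $\dot A$ takes values in $\C\cdot A_0(m_c)$, so it is trivial on every cyclic parabolic subgroup. A class in $H^1(\Gamma,\hG)$ with this property is zero, by the Calabi--Weil theorem for finite volume manifolds (\cite{Ga}; see \cite[Chapter 8]{Ka2}). Thus $z\in H^1(\Gamma,V)$.

Put the cusp $c$ at infinity in the half-space model of $\mh^3$, and let $p\in V$ be the corresponding null vector. Let $\nu$ and $\nu'$ be unit normals to vertical planes parallel to $\mu_c$ and to $m_c$. As $\xi_c\ne0$, we have $\E\nu{\nu'}\neq0$. The kernel of $A_0(m_c)$ on $V$ is spanned by $p$ and $\nu'$. The constant forms with values in $\R p$ are the exact forms $A_0(\cdot)v$, $v\in p^\perp$.

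Consider the closed forms
\[
b_c:\ \mu_c\mapsto0,\ \ \lambda_c\mapsto\nu,\qquad\qquad b_c':\ \mu_c\mapsto\nu',\ \ m_c\mapsto0 .
\]
By the above, $z$ restricts to a multiple $\sigma_cb'_c$. By Proposition \ref{CUSP}, for a suitable sign of $\nu$, the derivative of $\rho_x$ in the direction $\dot x$ restricts to $d\Theta_c(\dot x)\,b_c$. Moreover $\int_{T_c}\langle b'_c\wedge b_c\rangle=\E{\nu'}\nu\neq0$.

By non-degeneracy, some class $z'\in H^1(\Gamma,V)$ restricts to $b_c$ on $T_c$ and to zero on the other tori. Stokes' theorem for $\langle z\wedge z'\rangle$ gives $\sigma_c=0$. So $z$ vanishes on all the tori. By Lemma \ref{MV} it is the derivative in some direction $\dot x$. Since the classes $b_c$ are non-zero, $d\Theta_c(\dot x)=0$ for every $c$. \cvd

\chapter{From cusped manifolds towards spacetimes}\label{FILL}

In this chapter $N$ comes from a non-degenerate pattern with a mirror $\iota$. Our aim is the following Dehn filling theorem.

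\begin{teo}\label{DEHN}
Fix numbers $\xi^0_c\neq0$ with $\xi^0_{\iota c}=-\xi^0_c$, a constant $C\geq1$, and $0<\eps<1$. There is an invariant neighbourhood $U$ of $0$ in $Z$ with the following property.

Let $k_c>0$ satisfy $k_{\iota c}=k_c$ and $k_c\leq Ck_{c'}$ for all $c,c'$, and let $F$ be the potential {\rm(\ref{POT})} with data $k,\xi^0$. Then there are pairwise distinct closed hyperbolic Dehn fillings $M_j$ of $N$ and, for $\kappa=\pm1$, $\iota$-odd forms $\beta_j$ on $U\cap Z_\kappa$ that ${\rm C}^1$-converge to $dF$, such that:
\smallskip

(1) The zero set of $\beta_j$ is identified, by the restriction of a smooth embedding, with an open subset of $\Xx_\kappa(M_j)$. This identifies $\ker D\beta_j$ with $H^1(\pi_1M_j,\Ad\,\rho)$.
\smallskip

(2) The representations in this subset are $\eps$-almost Fuchsian.
\smallskip

(3) The origin is a zero of $\beta_j$, and corresponds to the hyperbolic structure of $M_j$. No other zero is Fuchsian.
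\end{teo}

The slopes will not depend on $\kappa$. So we fix $\kappa$, and write $G=G_\kappa$ and $d=\dim Z_\kappa$.

\section{Two Lagrangian submanifolds}

The copies of $P$ tessellate $N$. An $\iota$-invariant regular neighbourhood of the dual graph is a handlebody; let $\Sigma$ be its boundary and $g$ its genus. The rest of the compact core of $N$ is a compression body $K$, made of collars of the tori $T_c$ and of $1$-handles along the edges. The group $\pi_1K$ is the free product of the groups $\pi_1T_c$ and of a free group of rank $g-\#\{c\}$.

The group $\rho_0(\Gamma)$ has trivial centralizer in $G$ and preserves no non-zero isotropic subspace of $E_\kappa$. Hence $G$ acts freely and properly near $\rho_0$ on $\Hom(\pi_1\Sigma,G)$ \cite{JM}. The quotient $\Rr$ is a manifold of dimension $20(g-1)$, with the symplectic form
\[
\omega(z,z')=\int_\Sigma\mathbf b(z\wedge z')
\]
of Goldman \cite{Go}. Here $\mathbf b$ is the invariant form on $\gG$ equal to ${\rm Re\,tr}$ on $\hG=\mathfrak{sl}(2,\C)$. All our constructions are local at $[\rho_0]$, and we represent points of $\Rr$ by points of an $R$-invariant slice through $\rho_0$.

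The commuting involutions $R$ and $\iota$ act on $\Rr$ and fix $[\rho_0]$. The first preserves $\omega$ and the second changes its sign. The representations that extend to the handlebody form an invariant Lagrangian submanifold $L$.

Put
\[
Y_\delta=\begin{pmatrix}0&1\\ \delta&0\end{pmatrix}\in\hG,\qquad\delta\in\R .
\]
Realize $V$ as the Hermitian $2\times2$ matrices, and let $\nu\in V$ be a unit vector fixed by $PSL(2,\R)$. A direct computation shows that the centralizer $\zG_\delta$ of $Y_\delta$ in $\gG$ has the basis
\begin{equation}\label{CENT}
Y_\delta,\quad iY_\delta,\quad\nu,\quad p_\delta=[iY_\delta,\nu],\qquad\text{and that}\qquad[iY_\delta,p_\delta]=-4\delta\,\nu .
\end{equation}
The point is that these centralizers form a smooth bundle of rank $4$ across $\delta=0$. Fix an $R$-invariant complement $\mG$ of $\zG_0$ in $\gG$.

We use parameters $(\delta,\xi)=(\delta_c,\xi_c)_c$ close to $(0,\xi^0)$, and put $m_c=\lambda_c+\xi_c\mu_c$. At each cusp we identify $\hG$ with $\mathfrak{sl}(2,\C)$ in such a way that $A_0(\lambda_c+\xi_c^0\mu_c)=Y_0$. Consider the representations of $\pi_1K$ whose logarithm at each cusp has the form
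\begin{equation}\label{LPRIME}
\big(A(m_c),A(\mu_c)\big)=\Ad(\exp X)\,(Y_{\delta_c},Y'),\qquad X\in\mG\text{ small},\quad Y'\in\zG_{\delta_c}.
\end{equation}
They form a submanifold of dimension $10g$, which depends smoothly on $(\delta,\xi)$ and is invariant under small conjugations. Let $L_{\delta,\xi}\subset\Rr$ be its quotient.

Let $z,z'$ be tangent to paths of representations of $\pi_1K$. Stokes' theorem gives, for a suitable orientation of $\Sigma$,
\begin{equation}\label{STOKES}
\omega(z,z')=\sum_c\Big(\mathbf b\big(\dot A(\mu_c),\dot A'(m_c)\big)-\mathbf b\big(\dot A(m_c),\dot A'(\mu_c)\big)\Big).
\end{equation}
In this formula the paths may be conjugated independently at each cusp. For vectors tangent to $L_{\delta,\xi}$ we can thus assume $\dot A(m_c)=0$. Hence $L_{\delta,\xi}$ is Lagrangian.

It is $R$-invariant. The mirror sends $(\mu_c,\lambda_c)$ to $\pm(\mu_{\iota c},-\lambda_{\iota c})$. So $L_{\delta,\xi}$ is also $\iota$-invariant when the parameters are {\it symmetric}, that is, $\delta_{\iota c}=\delta_c$ and $\xi_{\iota c}=-\xi_c$.

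We call $(\delta,\xi)$ {\it filling parameters} if $\delta_c=-\pi^2/q_c^2$, where $q_cm_c$ is a primitive integral class. Let $M$ be the Dehn filling along these classes.

\begin{lem}\label{OPEN}
For filling parameters, $L\cap L_{\delta,\xi}$ is an open subset of $\Xx_\kappa(M)$. At each of its points, $TL\cap TL_{\delta,\xi}=H^1(\pi_1M,\Ad\,\rho)$.
\end{lem}
\Dim The element $q_cY_{\delta_c}$ generates a rotation by $2\pi$, so points of $L\cap L_{\delta,\xi}$ are representations of $\pi_1M$. For a nearby representation of $\pi_1M$, the element $q_cA(m_c)$ generates a homomorphism from the circle to $G$. Such homomorphisms are locally rigid, so $A(m_c)$ stays in the local orbit of $Y_{\delta_c}$. Since $A(\mu_c)$ commutes with it, (\ref{LPRIME}) holds. The same argument applies to tangent vectors, because homomorphisms of the circle are infinitesimally rigid. \cvd

\section{The potential}\label{POTSEC}

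For $x\in Z_\kappa$, the pair $(A(m_c),A(\mu_c))$ of $\rho_x$ is conjugate, by an element close to $1$, to
\[
(Y_0,\zeta_cY_0),\qquad\zeta_c=\frac1{\xi_c+i\sqrt{W_c(x)}}\ .
\]
By Lemma \ref{MV} we can regard $Z_\kappa$ as a submanifold of $\Rr$, and it lies in $L\cap L_{0,\xi}$. Proposition \ref{CLEAN} says that
\[
T_0Z_\kappa=T_0L\cap T_0L_{0,\xi^0}.
\]
We now perturb this clean intersection, in the manner of Weinstein \cite{We}.

Take a chart of $\Rr$ in which $R$, $\iota$ and $L$ are linear. Let $T'$ be an invariant complement of $T_0L+T_0L_{0,\xi^0}$. It has dimension $d$, and $\omega$ pairs it perfectly with $T_xZ_\kappa$ for small $x$. The subspace $L\oplus T'$ is transverse to $L_{\delta,\xi}$. Their intersection is a $d$-manifold which depends smoothly on $(\delta,\xi)$, and equals $Z_\kappa$ for $\delta=0$. By means of an equivariant linear projection to $T_0Z_\kappa$, we parametrize it by an embedding
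\[
j_{\delta,\xi}:Z_\kappa\to\Rr,\qquad j_{0,\xi}={\rm id}.
\]
Let $j'_{\delta,\xi}$ be its $T'$-component, and define a $1$-form on $Z_\kappa$ by
\[
\beta_{\delta,\xi}(z)=\omega_x\big(z,j'_{\delta,\xi}(x)\big),\qquad z\in T_xZ_\kappa .
\]
Then $j_{\delta,\xi}$ maps the zeros of $\beta_{\delta,\xi}$ onto $L\cap L_{\delta,\xi}$, and maps $\ker D\beta_{\delta,\xi}$ onto $TL\cap TL_{\delta,\xi}$.

The construction is equivariant. For symmetric parameters $\beta_{\delta,\xi}$ is $\iota$-odd. For all parameters it is invariant under $R$, which acts on $Z_\kappa$ as $x\mapsto-x$. Hence $\beta_{\delta,\xi}(0)=0$, and $j_{\delta,\xi}(0)$ takes values in $H$.

\begin{lem}\label{FIRST}
In the ${\rm C}^1$ norm near $0$, and uniformly in $\xi$,
\[
\beta_{\delta,\xi}=\sum_c\delta_c\ d\Big(\frac{\xi_c}{\xi_c^2+W_c}\Big)+O(|\delta|^2).
\]
\end{lem}
\Dim We have $\beta_{0,\xi}=0$. Let $z\in T_xZ_\kappa$, and let $z'$ be the derivative of $j_{\delta,\xi}(x)$ with respect to $\delta_c$ at $\delta=0$. The $L$-component of $z'$ is $\omega$-orthogonal to $z$. So the derivative of $\beta_{\delta,\xi}(z)$ is $\omega(z,z')$.

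We compute it by (\ref{STOKES}), normalizing $\rho_x$ at each cusp $c'$ to $(Y_0,\zeta_{c'}Y_0)$. For $z$ we have $\dot A(m_{c'})=0$ and $\dot A(\mu_{c'})=d\zeta_{c'}(z)\,Y_0$. The conjugating element in (\ref{LPRIME}) can be changed by the exponential of any smooth section of $\zG_\delta$. So along the second path we may assume that $A(m_{c'})=Y_{\delta_{c'}}$, with the above normalization at $\delta=0$. Only the cusp $c$ contributes, and
\[
\omega(z,z')={\rm Re\,tr}\big(d\zeta_c(z)\,Y_0\,\partial_\delta Y_\delta\big)=d({\rm Re}\,\zeta_c)(z).
\]
Finally ${\rm Re}\,\zeta_c=\xi_c/(\xi_c^2+W_c)$. \cvd

\section{Cauchy surfaces}

\begin{lem}\label{GEOM}
Consider a sequence of filling parameters tending to $(0,\xi^0)$, with bounded ratios $\delta_c/\delta_{c'}$, and a sequence of zeros $x$ of $\beta_{\delta,\xi}$ tending to $0$. Then $\rho=j_{\delta,\xi}(x)$ is eventually $\eps$-almost Fuchsian. If $x=0$ throughout, then $\rho$ is eventually the holonomy of a hyperbolic structure on the filling.
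\end{lem}
\Dim {\it Step 1: the peripheral groups.} We show that an element tending to $1$ conjugates $\rho(\pi_1T_c)$ into $H$.

Let $\sigma(x,\delta,\xi)$ be the $\nu$-coordinate, in the basis (\ref{CENT}), of the element $Y'$ that (\ref{LPRIME}) associates to $j_{\delta,\xi}(x)$. It is a smooth function of all its arguments. It vanishes for $x=0$, by $R$-invariance. It also vanishes for $\delta=0$. Indeed $Y'$ is then nilpotent, and the nilpotent elements of $\zG_0$ form the ideal ${\rm span}(Y_0,iY_0,p_0)$ of translations. Hence $\sigma=O(|x|\,|\delta|)$, and $\sigma/\delta_c\to0$ along our sequence.

For $\zeta\in\C$ and $a,s\in\R$ write
\[
\Ad\big(\exp(a\nu+sp_{\delta_c})\big)(\zeta Y_{\delta_c})=\zeta'Y_{\delta_c}+a'p_{\delta_c}+\delta_cs'\nu .
\]
The $\nu$-coordinate vanishes for $\delta_c=0$, so $(\zeta',a',s')$ is a smooth function of $(\zeta,a,s)$ and $\delta_c$. By (\ref{CENT}), to first order in $(a,s)$ it equals $(\zeta,\,-a\,{\rm Im}\,\zeta,\,4s\,{\rm Im}\,\zeta)$. As $\zeta_c(0)$ is not real, the inverse function theorem applies uniformly in $\delta_c$. Since $\sigma/\delta_c\to0$, we obtain elements $g_c\to1$ of $G$ with
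\[
A=\Ad(g_c)A',\qquad A'(m_c)=Y_{\delta_c},\qquad A'(\mu_c)=\zeta Y_{\delta_c},\qquad A'\to A_0 .
\]
For $x=0$ we have $g_c\in H$.
\smallskip

{\it Step 2: the solid tori.} This is Thurston's construction \cite{Th}. In the half-space model let $\gamma(r)=(0,e^r)$. The axis of $Y_{\delta_c}$ has endpoints $\pm i|\delta_c|^{-1/2}$, and meets $\gamma$ orthogonally at $r_c=-\frac12\log|\delta_c|$. Fix a large $r_0$ and put
\[
\phi_c(v,r)=\exp(A'(v))\,\gamma(r),\qquad v\in H_1(T_c,\R),\quad r_0\leq r<r_c .
\]
These are cylindrical coordinates about the axis. The primitive class $q_cm_c$ makes exactly one turn. So $\phi_c$ develops a hyperbolic structure on $T_c\times[r_0,r_c)$ whose completion is a smooth solid torus with meridian $q_cm_c$. On compact sets $\phi_c$ converges smoothly to the developing map $\phi_0$ of $N$, restricted to the cusp.
\smallskip

{\it Step 3: gluing.} Let $N_0$ be the compact part of $N$ bounded by the tori $r=r_0+1$. Choose a compactly supported function $\chi$ on $\tilde N_0$ whose $\Gamma$-translates have sum $1$. The maps
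\[
q\mapsto\sum_{h\in\Gamma}\chi(h^{-1}q)\,\rho(h)\,\phi_0(h^{-1}q)\in E_\kappa
\]
are $\rho$-equivariant and converge smoothly to $\phi_0$ on compact sets. On the collars $r_0\leq r\leq r_0+1$ we interpolate between them and $g_c\phi_c$ by a fixed cut-off function of $r$. Then we project radially to $Q_\kappa$.

This defines an equivariant map on the universal covering of the filling. Over the solid tori it is a totally geodesic spacelike immersion. Over $N_0$ it converges to $\phi_0$, so it is eventually a spacelike immersion whose principal curvatures tend to $0$. For $x=0$ it takes values in $\mh^3$, and so develops a hyperbolic structure. \cvd

\noindent{\it Proof of Theorem \ref{DEHN} :} By Lemma \ref{GEOM} and an argument by contradiction, there is a neighbourhood $U$ with the following property. For all filling parameters close enough to $(0,\xi^0)$, with ratios $\delta_c/\delta_{c'}$ at most $2C$, the zeros of $\beta_{\delta,\xi}$ in $U\cap Z_\kappa$ are $\eps$-almost Fuchsian, and the origin is a hyperbolic holonomy.

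Given $k$, take one cusp $c$ in each $\iota$-orbit. Choose primes $q_c\sim j/\sqrt{k_c}$ and integers $p_c$, prime to $q_c$, such that $\xi_c=a_c+p_c/q_c\to\xi_c^0$ as $j\to\infty$. Transport these slopes by $\iota$ to the other cusps. We get symmetric filling parameters and fillings $M_j$. By Lemma \ref{FIRST},
\[
\beta_j=-\frac{j^2}{\pi^2}\,\beta_{\delta,\xi}\longrightarrow dF .
\]
Statement (1) is Lemma \ref{OPEN}, and (2) holds by the choice of $U$.

A Fuchsian representation close to $\rho_0$ fixes a line close to $\R e$. So a small conjugate of it takes values in $H$, and its class is fixed by $R$. As $Rj_{\delta,\xi}(x)=j_{\delta,\xi}(-x)$, this happens only for $x=0$, which proves (3).

The core geodesics of the solid tori have lengths tending to $0$. So the $M_j$ are pairwise distinct after passing to a subsequence. \cvd

\chapter{From polynomials towards patterns}\label{DESIGN}

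Let $n=2m$, $X_1$ and $X_{-1}$ be as in Theorem \ref{MAIN}. We construct a pattern and a potential whose differential has these manifolds as regular zero sets.

For a cusp $c$ and $\xi>0$ put
\[
S_{c,\xi}=\frac\xi{\xi^2+W_c}-\frac\xi{\xi^2+W_{\iota c}}\ .
\]
This function on $Z$ is even and $\iota$-odd. Consider a combination $\sum k_cS_{c,\xi_c}$, with one cusp from each $\iota$-orbit and with non-zero real coefficients {\it of either sign}. It is a potential as in Theorem \ref{DEHN}, because the sign of $k_c$ can be moved to $\xi_c$.

\section{Patterns defined by words}

Take $m$ octahedra. Colour their triangles black and white so that adjacent triangles have different colours. Antipodal triangles then have different colours as well.

Take also a finite set of {\it letters}. A letter is an abstract triangle, and its three sides are called {\it slots}. We make a black and a white copy of each letter, and one copy, of the same colour, of each triangle of the octahedra. The sides of these copies are glued according to a list of {\it words}, in which every slot is used exactly once. There are two types of words.

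\begin{itemize}
\item For each edge $\alpha$ of an octahedron, between a black triangle $a$ and a white triangle $b$, there is an {\it edge word}. It consists of one slot of a letter $f_\alpha$; these letters are all distinct. The side $\alpha$ of the copy of $a$ is glued to this slot in the black copy of $f_\alpha$. The side $\alpha$ of the copy of $b$ is glued to it in the white copy.
\item An {\it ordinary word} is a sequence $(o_1,\dots,o_{2r})$ of slots, with indices modulo $2r$. We glue $o_{2i-1}$ to $o_{2i}$ in the black copies, and $o_{2i}$ to $o_{2i+1}$ in the white copies.
\end{itemize}

The direction in which two sides are glued is arbitrary. We get a black and a white closed triangulated surface. The cones over their components consist of tetrahedra, paired along the cones over the edges. Finally we pair the black copy of each letter with the white one, and the copy of each triangle of an octahedron with the original. If the result is connected, it is a pattern.

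Its faces are the letters, the triangles of the octahedra, and the {\it inner faces} (cones over edges). It has one cusp for each word, and one {\it inner cusp} for each vertex of the two surfaces. An inner cusp meets only inner faces. When the inner faces have angle zero, the equations $\Theta_c=0$ of the words read
\begin{equation}\label{WORDS}
\theta_a+\theta_b+\psi_\alpha(y)+\theta_{f_\alpha}=0,\qquad\qquad\sum_i\theta_{f(o_i)}=0,
\end{equation}
where $f(o)$ is the letter of the slot $o$.

\section{Circuits}

We use lists of words of a special form. The {\it initial letters} are the $f_\alpha$ and $2(n+1)$ further {\it free letters}. Choose an involution $\iota$ of these letters and of their slots, which fixes no letter and sends the edge word of $\alpha$ to that of $-\alpha$.

Each initial letter has at least two slots outside the edge words. So we can choose one such slot from each $\iota$-orbit, in such a way that every initial letter is represented. The chosen slots form the {\it stock}. We then perform finitely many of the following operations, each of which creates one letter and one word.

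\begin{itemize}
\item {\it Copy.} Take from the stock a slot of a letter $f$, and form a word with one slot of a new letter $f'$. Add the other two slots of $f'$ to the stock. The equation is $\theta_{f'}=-\theta_f$.
\item {\it Mean.} Take two slots, of letters $f$ and $f'$, and form a word with two slots of a new letter $f''$. Add its third slot to the stock. The equation is $\theta_{f''}=-(\theta_f+\theta_{f'})/2$.
\end{itemize}

At the end we make the size of the stock odd, by one more copy if necessary. We form a {\it last word} out of the whole stock and the three slots of a new letter.

Finally we add a letter $\iota f$ for each new letter $f$, and the word $(\iota o_2,\dots,\iota o_{2r},\iota o_1)$ for each ordinary word $(o_1,\dots,o_{2r})$. Then $\iota$ exchanges the black and the white gluings, and we choose the directions of the gluings symmetrically. We call the result a {\it circuit}.

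\begin{lem}\label{CIRC}
A circuit is a non-degenerate pattern, and $\iota$ is a mirror. Coordinates on $Z$ are given by $y$, the angles of the triangles of the octahedra, the angles of the free letters, and the vector $w$ of inner angles, which ranges over the linear space defined by the equations of the inner cusps. The trace of $\iota$ on $T_0Z$ is $n$. The function
\[
\Phi=\sum_{c\ {\rm inner,\ black}}S_{c,1}
\]
depends only on $w$, and has a non-degenerate critical point at $w=0$.
\end{lem}
\Dim Every operation returns a slot to the stock. So every initial letter is linked by a chain of words to the last word, and the pattern is connected. It is clear that $\iota$ is a mirror.

A linear relation among the inner equations is a function on the vertices of the two surfaces whose values at the ends of each edge add up to zero. Going around a triangle shows that it vanishes. So the inner equations are independent. Each remaining equation can be solved, in order, for the angle of $f_\alpha$ or of the letter created with the word. This gives non-degeneracy and the coordinates.

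The mirror fixes the $2m$ coordinates $y$. It permutes freely the angles of the triangles and of the free letters, and exchanges the black and white parts of $w$. So its trace is $2m$.

By (\ref{W}), the Hessian of $W_c$ at an inner cusp is negative semidefinite. It vanishes on $w$ only if all angles around $c$ are zero. Each inner face meets an inner cusp. Hence the Hessian of $\Phi$ is the direct sum of a positive definite form on the black part and a negative definite form on the white part. \cvd

Put $Z^0=\{w=0\}\subset Z$. By the lemma and (\ref{WORDS}), the manifold $Z^0$ and the restrictions to it of the initial angles do not depend on the operations performed.

\begin{lem}\label{COPIES}
Let finitely many rational linear combinations $\ell$ of the initial angles be given, and an integer $r$. After multiplying each $\ell$ by a non-zero rational number, there is a circuit which has, for each $\ell$, $r$ cusps with
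\[
W_c=2+2\cos\ell\quad\text{on }Z^0,
\]
all these cusps lying in distinct $\iota$-orbits.
\end{lem}
\Dim Call the angle of the letter of a slot, as a function on $Z^0$, its value. Starting from one slot of value $\theta$, repeated copies produce as many slots of values $\theta$ and $-\theta$ as we need.

A multiple of $\ell$ is a sum of an even number of terms $\pm\theta_f$, with $f$ initial. Adding cancelling pairs, we make this number a power of $2$. Iterated means then give a slot whose value is a non-zero multiple of $\ell$, and we rename this multiple $\ell$.

Now perform $r$ successive copies. The cusp of each has four tetrahedral annuli, with angles $\ell,0,-\ell,0$ between them. Apply (\ref{W}). \cvd

The initial angles are not quite coordinates on $Z^0$. The missing directions are controlled by the edge words. In the $j$-th octahedron choose a black triangle $a_j$ and one of its edges, and let $c_j$ be the cusp of that edge. Put
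\[
F_0=\sum_{j=1}^mS_{c_j,1}.
\]

\begin{lem}\label{READ}
There are rational combinations $t_1,\dots,t_{n+b},s_1,\dots,s_b$ of the initial angles, with $b>n$, such that for every circuit:
\smallskip

(1) $\pi=(t,s):Z^0\to\C^{n+2b}$ is a submersion at $0$, and $\iota$ acts by $(t,s)\mapsto(t,-s)$;
\smallskip

(2) the Hessian of $F_0$ at $0$ is non-degenerate on $\ker d\pi$.
\end{lem}
\Dim Suppose that a tangent vector to $Z^0$ is killed by all the initial angles. By (\ref{WORDS}) it satisfies $\theta_a+\theta_b+\sqrt2\,y_i=0$ along each edge of each octahedron. The alternating sum of the four equations around the vertex $e_3$ gives $y_1=y_2$. By symmetry $y_1=y_2=y_3$, so $y=0$. The common kernel is therefore spanned by the vectors $u_j$ with $\theta=1$ on the black and $\theta=-1$ on the white triangles of the $j$-th octahedron. Note that $\iota u_j=-u_j$.

Let $u'_j=\iota u_j'$ be the vector with $\theta=1$ on $a_j$ and on $-a_j$, and with all other coordinates zero. On $Z^0$ the function $W_{c_j}$ depends only on the coordinates of the $j$-th octahedron. Let $a=a_j$ and $a'$ be the triangles of the chosen edge. For $y=0$, formula (\ref{W}) gives
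\[
W_{c_j}=\tfrac52+\sqrt2\,(\cos\theta_a+\cos\theta_{a'})+2\cos(\theta_a+\theta_{a'}).
\]
So its Hessian takes the value $-\sqrt2$ on $(u_j,u'_j)$, and the Hessian of $W_{\iota c_j}$ takes the value $\sqrt2$. The Hessian of $F_0$ thus pairs $u_j$ non-trivially with $u_j'$. Both vectors are isotropic, because $F_0$ is $\iota$-odd. Hence the Hessian is non-degenerate on $T^0={\rm span}(u_j,u_j')_{j}$.

The initial angles take integer values on the $u'_j$. So the annihilator of $T^0$ is spanned by rational combinations of them, and we choose a basis of it consisting of such combinations which are eigenvectors of $\iota$. The trace of $\iota$ on $T^0$ is zero, so on the annihilator it is $n$. The free letters give $b\geq n+1$. \cvd

\section{The target polynomial}

\begin{lem}\label{POLY}
There is a real polynomial $\Pp(t,s)$, even and $\iota$-odd, with the following properties. On $\R^{n+2b}$ the form $d\Pp$ has a regular zero set diffeomorphic to $X_1$. On $i\R^{n+2b}$ it has one diffeomorphic to $X_{-1}$. The origin is a regular zero, and belongs to neither set.
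\end{lem}
\Dim Since $b>n$, we can embed $X_\kappa$ in the half-space $\{t_1>0\}$ of $\R^{n+b}$, and its normal bundle, being stably trivial, is trivial. So $X_\kappa$ is the zero set of a submersion $\Psi_\kappa:O_\kappa\to\R^b$ defined on a compact tubular neighbourhood.

The maps $t\mapsto\kappa\,t\otimes t$ embed $O_1$ and $O_{-1}$, with disjoint images, in the space of symmetric matrices. By Weierstrass' theorem there is a polynomial map $q$ on that space such that $q(\kappa\,t\otimes t)$ is ${\rm C}^1$-close to $\Psi_\kappa(t)/t_1$ on $O_\kappa$, for both signs.

Let $\Psi(t)$ be the sum of $t_1q(t\otimes t)$ and of a small linear map, chosen so that $d\Psi(0)$ is onto. Then $\Psi$ is odd, $\Psi(t)$ is close to $\Psi_1(t)$ on $O_1$, and $\Psi(it)/i$ is close to $\Psi_{-1}(t)$ on $O_{-1}$. These two maps cut out transversely copies of $X_1$ and $X_{-1}$. Put
\[
\Pp(t,s)=s\cdot\Psi(t).
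\]
Where $d\Psi$ is onto, the zeros of $d\Pp$ are given by $\Psi(t)=0$ and $s=0$, and the Hessian has rank $2b$ there. \cvd

\section{Proof of the universality theorem}

Let $2D\geq2$ bound the degree of $\Pp$. Let $\Jj$ be the space of real polynomials in $(t,s)$ of degree at most $2D$ that are even and $\iota$-odd.
\smallskip

{\it Step 1: the circuit.} Choose finitely many rational linear forms $\ell$ in $(t,s)$ such that, for each $j\leq D$, the powers $\ell^{2j}$ span the homogeneous polynomials of degree $2j$. Apply Lemma \ref{COPIES} with $r=D+1$, and call the resulting cusps $c(\ell,\xi)$, $\xi=1,\dots,D+1$. This fixes the pattern and the manifold $N$. On $Z^0$ we have
\[
S_{c(\ell,\xi),\xi}=g_\xi(\ell)-g_\xi(\ell\circ\iota),\qquad
g_\xi(z)=\frac\xi{\xi^2+2+2\cos z}=\sum_{j\geq0}\frac{\xi\,(2-2\cos z)^j}{(\xi^2+4)^{j+1}}\ .
\]
By Vandermonde's determinant, any $D$ of the $D+1$ functions $g_\xi$ form a basis of the even power series, modulo constants and terms of degree $>2D$. Consequently the linear map which sends $k=(k_{\ell,\xi})$ to the $2D$-jet of
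\[
S_k=\sum_{\ell,\xi}k_{\ell,\xi}\,S_{c(\ell,\xi),\xi}
\]
on $Z^0$ is onto $\Jj$. Moreover its kernel contains a vector with no zero entry.
\smallskip

{\it Step 2: reduction to the variables $(t,s)$.} Let $F_1$ be the sum of the $S_{c,1}$ over representatives of those $\iota$-orbits of cusps that do not occur in $\Phi$, $F_0$ or $S_k$. For a small real $\tau\neq0$ put
\[
F_{k,\tau}=\tau^{-1}\Phi+F',\qquad F'=F_0+S_k+\tau F_1 .
\]
This is a potential as soon as $k$ has no zero entry.

Extend $\pi$ to $Z$ by the same linear formulas, and complete $(\pi,w)$ to coordinates $(\pi,u,w)$. The critical points of $F_{k,\tau}$ along the fibres of $\pi$ are the solutions of
\[
\partial_uF'=0,\qquad\partial_w\Phi+\tau\,\partial_wF'=0 .
\]
These equations make sense for $\tau=0$. There, at the origin, their Jacobian in $(u,w)$ is block triangular. It is invertible by Lemmas \ref{CIRC} and \ref{READ}, since on $Z^0$ the function $S_k$ depends only on $\pi$.

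So, locally in $k$, there is a unique small solution $(u,w)$, holomorphic in $(\pi,k,\tau)$, and $w=O(\tau)$. Let $F^{\red}_{k,\tau}(t,s)$ be the value of $F_{k,\tau}$ at this solution. As $\Phi=O(|w|^2)$, it extends holomorphically to $\tau=0$, and
\[
F^{\red}_{k,0}=F_0^{\red}+S_k|_{Z^0},
\]
where $F_0^{\red}$ does not depend on $k$.

By uniqueness, the solution commutes with $\iota$, with $x\mapsto-x$ and with complex conjugation. Hence $F^\red_{k,\tau}$ is even, $\iota$-odd and has real coefficients. Its real (imaginary) critical points near $0$ correspond to those of $F_{k,\tau}$ on $Z_1$ (on $Z_{-1}$), and the Hessians have kernels of the same dimension. So regular zeros and regular zero sets of the two differentials correspond.
\smallskip

{\it Step 3: prescribing the jet.} Let $J(k,\tau)\in\Jj$ be the $2D$-jet of $F^\red_{k,\tau}$. By Step 1, $J(\cdot,0)$ is an affine surjection, and it vanishes at some $k$ with no zero entry. By the implicit function theorem we can fix $\tau\neq0$, and $k^0$ with no zero entry, such that $J(k^0,\tau)=0$ and $J(\cdot,\tau)$ is a submersion at $k^0$.

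The polynomials $\eta^{2D+1}\Pp(t/\eta,s/\eta)$ tend to $0$ in $\Jj$ as $\eta\to0^+$. So they equal $J(k(\eta),\tau)$ for suitable $k(\eta)\to k^0$. Write $F_\eta=F_{k(\eta),\tau}$. The functions $F^\red_\eta$ are even, holomorphic and uniformly bounded on a fixed neighbourhood of $0$. Hence their Taylor remainders are uniformly $O(|(t,s)|^{2D+2})$, and
\[
\eta^{-2D-1}F^\red_\eta(\eta t,\eta s)\longrightarrow\Pp(t,s)
\]
on compact subsets of $\C^{n+2b}$, with all derivatives.

By Lemmas \ref{POLY} and \ref{ODD}, for small $\eta$ the form $dF_\eta$ has a regular zero set in $Z_\kappa\setminus\{0\}$ diffeomorphic to $X_\kappa$, at distance $O(\eta)$ from the origin. The origin is a regular zero as well.
\smallskip

{\it Step 4: filling.} As $\eta\to0$, the coefficients of $F_\eta$ tend to non-zero limits. So the data $\xi^0$ and $C$ of Theorem \ref{DEHN}, and therefore the neighbourhood $U$, can be taken independent of $\eta$. Fix $\eta$ so small that both regular zero sets lie in $U$, and apply that theorem to $F_\eta$.

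By Lemma \ref{ODD}, for large $j$ the form $\beta_j$ has a regular zero set in $(U\cap Z_\kappa)\setminus\{0\}$ diffeomorphic to $X_\kappa$. By Theorem \ref{DEHN}(1) it is a smooth union of components of $\Xx_\kappa(M_j)$. This is statement (1) of Theorem \ref{MAIN}. Statement (2) follows from Theorem \ref{DEHN}(2), (3) and Lemma \ref{AF}.

The origin is a regular zero of $\beta_j$. So at the hyperbolic holonomy
\[
\dim H^1(\pi_1M_j,\hG)+\dim H^1(\pi_1M_j,V)=n .
\]
The first summand is zero by Calabi--Weil rigidity, and (3) follows. Finally the $M_j$ are pairwise distinct, and their volumes are less than that of $N$ \cite{Th}. \cvd

\chapter{Complements}\label{COMP}

\section{Examples of components}

{\it Proof of Corollary \ref{COR} :} Closed hypersurfaces of Euclidean spaces are stably parallelizable.

A finitely presented group is the fundamental group of a finite $2$-complex in $\R^5$. The boundary of a smooth regular neighbourhood is a closed $4$-manifold with the same fundamental group. This gives (1).

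Embed a finite complex in $\R^n$ with $n$ even, and let $O$ be a smooth regular neighbourhood. The double of $O$ is a hypersurface of $\R^{n+1}$. It retracts onto $O$, and hence onto the complex. This gives (2).

Orientable surfaces are hypersurfaces, and homotopy spheres are stably parallelizable by Kervaire--Milnor \cite{KeM}. This gives (3). \cvd

\section{Open questions}

\paragraph{(1) Other manifolds.} A regular zero set has trivial normal bundle in a vector space, and each octahedron adds $2$ to its dimension. So the hypotheses of Theorem \ref{MAIN} cannot be dropped within our construction. Is every closed manifold, or even every compact real algebraic set, homeomorphic to a union of components of an AdS moduli space?

\paragraph{(2) The remaining components.} Theorem \ref{MAIN} prescribes some components of $\Xx_{\pm1}(M)$, and does not describe the others. Which topologies can the component of a Fuchsian point have?

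\paragraph{(3) Higher dimensions.} Hyperbolic Dehn filling is special to dimension $3$. Does universality hold over closed hyperbolic manifolds of dimension at least $4$?

\end{document}
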